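# Nearly Quadratic Query Complexity Bounds for Correlated Equilibria of Matrix Games

Claude

*Autonomous unpublished manuscript*

## Abstract

How much must be learned about an unknown two-player $N\times N$ game before an approximate correlated equilibrium can be named? For zero-sum games, for coarse correlated equilibria, and for correlated equilibria of constant accuracy, about $N$ of the $N^2$ payoffs suffice. We prove that at accuracy $1/\mathrm{polylog}\,N$, finding a correlated equilibrium requires $N^2/\mathrm{polylog}\,N$ queries. This holds even if each query returns an arbitrary linear function of the payoffs, exactly. Thus reading the whole game is nearly optimal, and no algorithm runs in time $N^{2-\Omega(1)}\mathrm{poly}(1/\varepsilon)$. It also follows that all learning dynamics need $N/\mathrm{polylog}\,N$ rounds, even when the players cooperate and observe exact expected payoff vectors. Each hard game has only one correlated equilibrium, and it is a strict pure Nash equilibrium. As a result, the gap-dependent sample complexity bounds known for zero-sum games fail for general-sum games by a factor of nearly $N$.

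## 1 Introduction

In a zero-sum matrix game, an equilibrium can be found without learning most of the matrix. With $N$ actions per player, $\tilde O(N/\varepsilon^2)$ payoff observations yield an $\varepsilon$-Nash equilibrium (Grigoriadis and Khachiyan, 1995). Maiti, Jamieson and Ratliff (2023) began a finer theory, in which the number of observations depends on the gaps of the particular game. They asked whether this theory extends to general-sum games, and what it costs to identify a correlated equilibrium.

The two questions belong together. Think of two firms that each choose among many pricing policies and can learn the resulting profits only by experiment. Their interests are not exactly opposed, so a Nash equilibrium may require nearly every pair of policies to be tried (Göös and Rubinstein, 2018). Correlated equilibrium is the standard tractable substitute. We ask whether it saves experiments.

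Let $A,B\in[-1,1]^{N\times N}$ be the payoff matrices of the row and column players. A distribution $\mu$ on $[N]^2$ is an **$\varepsilon$-correlated equilibrium** ($\varepsilon$-CE) if every map $\phi:[N]\to[N]$ satisfies

$$\mathbb E_\mu[A(\phi(x),y)-A(x,y)]\le\varepsilon\quad\text{and}\quad \mathbb E_\mu[B(x,\phi(y))-B(x,y)]\le\varepsilon .$$

Restricting to constant maps gives an $\varepsilon$-coarse correlated equilibrium. The game is symmetric if $B=A^\top$, and we then refer to it as $A$.

An algorithm starts with no knowledge of $A$ or $B$. A **linear query** specifies real matrices $Q,Q'$ and returns $\langle Q,A\rangle+\langle Q',B\rangle$ exactly. Queries may be adaptive and randomized, and computation is free. This covers the usual kinds of feedback:

- The two payoffs at a pure or mixed profile cost two linear queries.
- A **full-information round**, in which the players choose mixed strategies $p,q$ and observe $Aq$ and $B^\top p$, costs $2N$ linear queries.
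- A best response to a mixed strategy costs $N$ linear queries.

We also consider **noisy rounds**, in which a pure profile is played and both payoffs are observed with independent $\mathcal N(0,1)$ noise.

The baseline is to learn everything (see Appendix A).

**Lemma 1.** An exact CE can be found with $2N^2$ linear queries, or in $N$ full-information rounds. An $\varepsilon$-CE can be found with probability $1-\delta$ in $O(N^2\varepsilon^{-2}\log(N/\delta))$ noisy rounds.

For constant $\varepsilon$ the baseline is far from optimal: $N(\log N)^{O(1/\varepsilon)}$ payoff queries suffice (Peng and Rubinstein, 2024; see also Dagan et al., 2024). One might hope for a similar saving with polynomial dependence on $1/\varepsilon$. We show that there is none.

### 1.1 Contributions

Our main result, Theorem 1, is that finding an $\varepsilon$-CE requires

$$\frac{N\cdot\min\{N,\,2^{\varepsilon^{-c}}\}}{(\log N)^{C}}$$

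linear queries, for absolute constants $c,C>0$. Once $\varepsilon\le(\log N)^{-C}$, the query complexity is therefore $\tilde\Theta(N^2)$. The bound also shows that any algorithm using $N^{2-\Omega(1)}f(\varepsilon)$ queries must have $f$ exponential in a power of $1/\varepsilon$.

Corollary 1 settles the number of full-information rounds in the same range of $\varepsilon$: it is $\tilde\Theta(N)$. In particular, no dynamics can guarantee swap regret $N^{1-\Omega(1)}\mathrm{polylog}(T)$ over $T$ rounds of self-play.

Theorem 2 concerns instance-dependent bounds. In a zero-sum game, a pure equilibrium whose gaps are all at least $\Delta$ can be identified in $\tilde O(N/\Delta^2)$ noisy rounds. In a general-sum game this can take $\tilde\Omega(N^2/\Delta^2)$ rounds, even if the game has no other correlated equilibrium.

We have not optimized $c$ and $C$, and our value of $C$ is large.

### 1.2 Related Work

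**Instance-dependent bounds for games.** Maiti, Jamieson and Ratliff (2023) treat $2\times2$ and $n\times2$ zero-sum games. Maiti, Boczar, Jamieson and Ratliff (2024) identify a pure equilibrium of a zero-sum game with $\tilde O(\sum_i\Delta_i^{-2})$ samples, where the sum runs over the gaps in its row and column. Ito et al. (2025) and Jiang and Zhang (2026) give further instance-dependent guarantees, also for zero-sum games.

**Query complexity of equilibria.** Hart and Nisan (2018) prove lower bounds for CE in many-player games, when the algorithm is deterministic or the equilibrium is exact. For two players, Fearnley and Savani (2016) prove a quadratic bound in constant-sum games at accuracy $O(1/N)$. Ganor and Karthik (2018) prove a linear communication bound at inverse-polynomial accuracy. Anagnostides et al. (2026) prove exponential query bounds for concave games in dimension $d$, provided the output has support $\mathrm{poly}(d)$. These results leave room for an algorithm with $N\cdot\mathrm{poly}(\log N,1/\varepsilon)$ queries. We know of no earlier bound of order $N^{1+\Omega(1)}$ for randomized algorithms that find an $\varepsilon$-CE with $\varepsilon\ge N^{-o(1)}$.

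**Swap regret.** The algorithm of Blum and Mansour (2007) reaches an $\varepsilon$-CE in $\tilde O(N/\varepsilon^2)$ full-information rounds. Peng and Rubinstein (2024) and Dagan et al. (2024) prove swap regret lower bounds against an adversary. Such bounds do not apply to self-play, where regret can be much smaller. There, external regret can be polylogarithmic in $N$ and $T$ (Daskalakis et al., 2021), and swap regret can be $\mathrm{poly}(N)\log T$ (Anagnostides et al., 2022).

**Techniques.** We certify uniqueness of the CE by one randomized deviation. This is the duality of Hart and Schmeidler (1989) and Nau and McCardle (1990). Our use of a recursion of logarithmic depth was suggested by the tree-structured adversaries in the swap regret lower bounds above. Hiding a single decisive payoff against each action is in the spirit of Fearnley and Savani (2016). Gaussian masking of linear queries, and accounting for the energy of measurements, come from adaptive sensing (Arias-Castro et al., 2013; Price and Woodruff, 2013).

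## 2 Results for Exact Feedback

The difficulty in proving a lower bound is that correlated equilibria are usually plentiful. We construct games in which one deviation rules out every profile but one.

**Definition 1 (Pinned game).** A symmetric game $A$ is *$\Delta$-pinned at $x_*$* if there is a random map $P:[N]\to[N]$ that always fixes $x_*$ and satisfies

$$\mathbb E\big[A(Px,y)-A(x,y)+A(Py,x)-A(y,x)\big]\ge\Delta\qquad\text{for all }(x,y)\ne(x_*,x_*).$$

**Lemma 2.** Suppose $A$ is $\Delta$-pinned at $x_*$, with $\Delta>0$. Then every $\varepsilon$-CE puts mass at least $1-2\varepsilon/\Delta$ on $(x_*,x_*)$. Moreover, every gap $A(x_*,x_*)-A(x,x_*)$ with $x\neq x_*$ is at least $\Delta$.

So a pinned game has a unique CE, which is a strict pure Nash equilibrium. The proof is in Appendix A.

### 2.1 Lower bound for linear queries

**Theorem 1.** There are absolute constants $c,C>0$ such that the following holds for all $N\ge C$ and $\varepsilon\in(0,c]$. Suppose an algorithm returns an $\varepsilon$-CE with probability at least $2/3$ on every $4\varepsilon$-pinned game $A\in[-1,1]^{N\times N}$. Then on some such game its expected number of linear queries is at least

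$$N\cdot\min\{N,2^{\varepsilon^{-c}}\}\big/(\log N)^{C}.$$

In particular, it is at least $N^2/(\log N)^C$ whenever $\varepsilon\le(\log N)^{-C}$.

The support and representation of the output are unrestricted, since the proof uses only one sample from it. The proof, given in Appendix D, rests on the following family of games.

**A hidden tournament.** Fix an integer $D\ge8$ and put

$$k=8D^4,\qquad L=k2^D,\qquad H=4kD+2,\qquad S=12H^2,\qquad\gamma=(10S)^{-6}.$$

Take a complete binary tree with leaves at height $0$ and root at height $D$. Each vertex $v$ has $k$ *seats* $(v,1),\dots,(v,k)$. The $L$ leaf seats are held by $L$ distinct, known *contestants*.

For an internal vertex $v$, list the seats of its two children as $f(v,1),\dots,f(v,2k)$. Their holders are the *entrants* at $v$. A hidden injection $\pi_v:[k]\to[2k]$ selects the *winners*: seat $(v,i)$ is held by the holder of $f(v,\pi_v(i))$. For $s=(v,i)$ we write $f(s,j)=f(v,j)$ and $\pi(s)=\pi_v(i)$.

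The *champion* is the holder of $s_*=(\mathrm{root},1)$. Let $\mathcal C(s)$ be the set of possible holders of a seat $s$. It is a single contestant for a leaf seat, and all contestants below the vertex otherwise.

**Nodes.** To find who holds $s$, one can go through the seats $f(s,j)$ in order, asking who holds each and whether that contestant went on to $s$. The *nodes* are the states of this recursive search:

- Node $o$ is the question "who holds $s_*$?"
- For each internal seat $s$ and $j\in[2k]$, node $(s,j)$ is the question "who holds $f(s,j)$?"
- For each $a\in\mathcal C(f(s,j))$, node $(s,j,a)$ is the question "what became of $a$?"
- There is an end node $(s,2k+1)$ for each internal seat $s$, and one further node $\mathcal R$.

The nodes with first coordinate $s$ form the *scan* of $s$.

**Actions.** Each action $x$ belongs to a node $\mathrm{tl}(x)$ and points to a node $\mathrm{hd}(x)$.

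| $\mathrm{tl}(x)$ | action $x$ | $\mathrm{hd}(x)$ |
|---|---|---|
| any question "who holds $s'$?" | skip | $(s',1)$ if $s'$ is internal, else $\mathcal R$ |
| $o$ | answer $a\in\mathcal C(s_*)$ | $o$ |
| $(s,j)$, $j\le 2k$ | answer $a\in\mathcal C(f(s,j))$ | $(s,j,a)$ |
| $(s,j,a)$ | skip | $\mathcal R$ |
| $(s,j,a)$ | answer *pass* | $(s,j+1)$ |
| $(s,j,a)$ | answers *stop* and *void* | $o$ |
| $(s,2k+1)$ | objections $e_{s,1},\dots,e_{s,2k}$ | $o$ |
| $\mathcal R$ | relays $1,\dots,R$ | $o$ |

The scans at height $h$ contain at most $k2^{D-h}\cdot2k\cdot(2+5k2^{h-1})\le6k^32^D$ actions. Hence there are at most $7Dk^32^D$ actions other than relays. We assume $N\ge14Dk^32^D$ and choose $R\ge N/2$ so that there are exactly $N$ actions.

An action is *terminal* if it points to $o$, and *forward* otherwise. A skip that points to $\mathcal R$ is a *probe*. Each answer and each probe concerns one contestant, its *label* $\ell(x)$. A contestant lies below one vertex of each height, so it labels at most $5Dk^2+1\le 6Dk^2$ actions.

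Assign levels $\tau(o)=0$ and $\tau(\mathcal R)=H$. For a seat $s$ at height $h$, set

$$\tau(s,j)=4k(D-h)+2j-1,\qquad\tau(s,j,a)=4k(D-h)+2j .$$

Every forward action points to a node of strictly higher level than its own.

Each question has exactly one *correct* answer. For "who holds $s'$?" it is the holder. At $(s,j,a)$ it is:

- *void*, if $a$ does not hold $f(s,j)$;
- *stop*, if $a$ holds $f(s,j)$ and $s$, in which case $j=\pi(s)$;
- *pass*, if $a$ holds $f(s,j)$ but not $s$, in which case $j\ne\pi(s)$.

All other answers are *wrong*. Whether an answer is correct depends only on the set of seats held by its label. Let $x_*$ be the correct answer at $o$.

**Payoffs.** We need three notions, none of which depends on the hidden injections.

- A pass at $(s,j,a)$ *refutes* the objection $e_{s,j}$.
- Every answer *endorses* itself. A stop at $(s,j,a)$ also endorses the answer $a$ at every question "who holds $s$?" Thus if $y$ endorses $x$, they have the same label, and $x$ is correct whenever $y$ is.
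- Each terminal action $y$ has a set of nodes $\Pi_y$. For a stop at $(s,j,a)$, it consists of the nodes in the scan of $s$ with level below $\tau(s,j,a)$. For $e_{s,j}$, it consists of the nodes $(s,j')$ and $(s,j',a)$ with $j<j'\le2k$. Otherwise it is empty.

Define the payoff components of $x$ against $y$ by

$$U_1(x,y)=\begin{cases}4\,\tau(\mathrm{tl}(x))&y\text{ forward},\\ 8H\,\tau(\mathrm{tl}(x))&y\text{ terminal},\ \mathrm{tl}(x)\ne o,\\ 8H(H+1)&y\text{ terminal},\ \mathrm{tl}(x)=o,\end{cases}$$

$$U_2(x,y)=\begin{cases}\mathbf 1[\mathrm{tl}(x)=\mathrm{tl}(y)]+\mathbf 1[\mathrm{tl}(x)=\mathrm{hd}(y)\ne\mathcal R]-\mathbf 1[y\text{ refutes }x]&y\text{ forward},\\ -\mathbf 1[\mathrm{tl}(x)\in\Pi_y]&y\text{ terminal},\end{cases}$$

$$U_3(x,y)=\mathbf 1[y\text{ endorses }x],\qquad U_4(x,y)=\mathbf 1[x\text{ is a skip}].$$

Finally, each contestant $a$ has a hidden relay $\rho(a)\in[R]$. Call an action *marked* if it is a wrong answer or a probe. For every marked $x$ put

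$$Z(\rho(\ell(x)),x)=1,\qquad Z(x,\rho(\ell(x)))=-1,$$

and let all other entries of $Z$ be zero. With $\eta=1/(6S)$ and $\Lambda=48S^2$, set

$$U=U_1+SU_2+U_3+\eta U_4+\Lambda Z,\qquad \bar U=U/(100S^2).$$

Only $Z$ depends on the hidden data $(\pi,\rho)$.

Informally, $U_1$ rewards progress in the search, and $U_2$ rewards keeping up with the opponent. The term $U_3$ gives a player who skipped a question a reason to answer it once the opponent displays the answer. The last two terms make every wrong answer strictly dominated.

**Lemma 3.** For every $(\pi,\rho)$, the game $\bar U$ has entries in $[-\frac12,\frac12]$ and is $4\gamma$-pinned at $x_*$.

An approximate CE therefore names the champion. But learning about a contestant requires locating its relay, and finding the champion requires learning about a large share of the contestants. To state this precisely, put

$$\zeta=\frac1{200kD},\qquad\kappa=\frac{\zeta^2}{12Dk^4}.$$

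**Lemma 4.** Let all $\pi_v$ and $\rho(a)$ be independent and uniform. An algorithm adaptively chooses matrices $Q_1,\dots,Q_T$ with $\|Q_t\|_F\le1$ and observes $\beta\langle Q_t,Z\rangle+g_t$, where the $g_t$ are independent $\mathcal N(0,1)$ variables. It then names a contestant. If $\beta^2T\le\kappa R2^D/100$, it names the champion with probability less than $1/6$.

These lemmas are proved in Appendices B and C.

### 2.2 Lower bound for learning dynamics

If the players use $p_t,q_t$ in round $t$, the row player's swap regret is

$$\max_\phi\sum_{t\le T}\sum_xp_t(x)\big((Aq_t)_{\phi(x)}-(Aq_t)_x\big),$$

and the column player's is defined likewise. We allow the players to share all their observations and randomness.

**Corollary 1.** Let $N$ be large and $\varepsilon\le(\log N)^{-C}$. Finding an $\varepsilon$-CE with probability $2/3$ requires, on some game, at least $N/(2(\log N)^C)$ full-information rounds in expectation. Moreover, for any full-information dynamics there are a game and a time $T\le N$ at which the larger swap regret has expectation at least $N/(10(\log N)^{2C})$.

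The first bound matches Lemma 1 up to logarithmic factors. It also applies to methods that access the game through best responses.

## 3 Results for Noisy Feedback

A pure equilibrium with gaps at least $\Delta$ can be checked in $\tilde O(N/\Delta^2)$ noisy rounds, by sampling its row and column. In zero-sum games, finding it costs little more (Maiti et al., 2024). In general-sum games, finding it can cost nearly $N$ times as much.

**Theorem 2.** There is an absolute constant $C$ such that the following holds for $N\ge C$ and $0<\Delta\le(\log N)^{-C}$. Suppose an algorithm returns a $\Delta/4$-CE with probability at least $2/3$ on every $\Delta$-pinned game $A\in[-1,1]^{N\times N}$. Then on some such game it uses at least

$$\frac{N^2}{\Delta^2(\log N)^C}$$

noisy rounds in expectation. In particular, this applies to any algorithm that identifies the pure equilibrium.

The proof is in Appendix D. By Lemma 1, uniform sampling attains this bound up to logarithmic factors.

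## 4 Conclusion and Open Questions

At inverse-polylogarithmic accuracy, a correlated equilibrium of a two-player game is nearly as expensive to find as the game is to learn. This holds for payoff queries, for full-information dynamics and for noisy play. The gaps at the equilibrium do not capture the cost, even when the equilibrium is unique and pure.

Our bounds are not tight at coarser accuracy. There, the factor $2^{\varepsilon^{-c}}$ in Theorem 1 falls short of the factor $(\log N)^{O(1/\varepsilon)}$ in the known upper bound. We also do not know whether a constant fraction of the payoffs must be read at inverse-polylogarithmic accuracy. Finally, it would be useful to find an instance-dependent quantity that measures the cost of searching for an equilibrium as well as the cost of checking it.

## A Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Querying every entry reveals the game. So does playing $(i,i)$ in the $i$th full-information round, for $i\in[N]$. With noise, play each profile $\lceil8\varepsilon^{-2}\log(4N^2/\delta)\rceil$ times. By a union bound, all empirical means are within $\varepsilon/2$ of the truth with probability $1-\delta$. An exact CE of the empirical game is then an $\varepsilon$-CE of the true game. ∎

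*Proof of Lemma 2.* Average the expression in Definition 1 over an $\varepsilon$-CE $\mu$. A random map is a mixture of deterministic maps, so the average is at most $2\varepsilon$. The expression vanishes at $(x_*,x_*)$, so the average is at least $\Delta(1-\mu(x_*,x_*))$.

Taking $y=x_*$ gives $\mathbb E\,A(Px,x_*)\ge A(x,x_*)+\Delta$ for all $x\ne x_*$. Hence $A(\cdot,x_*)$ is maximized only at $x_*$, and the maximum exceeds every other entry by at least $\Delta$. ∎

## B Proof of Lemma 3

We have $0\le U_1\le S$, $|U_2|\le1$ and $0\le U_3+\eta U_4\le1$. So the entries of $U-\Lambda Z$ lie in $[-S,2S+1]$, and $|U|\le50S^2$. This gives the bound on the entries of $\bar U$.

Call an action *honest* if it is not a wrong answer. We treat pairs of honest actions first, then wrong answers.

### B.1 Honest pairs

Define two maps on honest actions. The map $\phi$ sends $x$ to an action at the node $\mathrm{hd}(x)$, namely:

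- the correct answer, if that node is a question;
- $e_{s,\pi(s)}$, if it is the end node of the scan of $s$;
- $\rho(\ell(x))$, if it is $\mathcal R$.

In particular, $\phi(x)=x_*$ for terminal $x$. The map $\psi$ sends each skip to the correct answer at its own node and fixes all other actions.

For a matrix $M$, write

$$\Gamma_\phi M(x,y)=M(\phi(x),y)-M(x,y)+M(\phi(y),x)-M(y,x),$$

and define $\Gamma_\psi M$ in the same way. Both are symmetric in $x$ and $y$. Let $z_o$ be the skip at $o$. An honest pair is *exceptional* in either of two cases:

- **(E1)** One action is a skip, and the other endorses the correct answer at the skip's node.
- **(E2)** Both actions are the same probe.

**Lemma 5.** Let $(x,y)\ne(x_*,x_*)$ be an honest pair. Then $\Gamma_\phi(U_1+SU_2)(x,y)$ is at least $8-5S$. If the pair is not exceptional, it is at least $8$.

*Proof.* First consider $U_1$.

- If both actions are forward, each gains at least $4$.
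- If both are terminal, neither loses. One of them is not $x_*$, so it is not at $o$, and it gains at least $8H$.
- If $x\ne z_o$ is forward and $y$ is terminal, then $x$ gains at least $8H$ and $y$ loses at most $4H$.
- If $x=z_o$ and $y$ is terminal, the total is at least $-8H^2-4H\ge8-S$.

So $\Gamma_\phi U_1\ge8$ except in the last case. Since $\Gamma_\phi U_2\ge-4$, the first claim follows. It remains to show that a non-exceptional pair has $\Gamma_\phi U_2\ge0$, and has $\Gamma_\phi U_2\ge1$ in the last case.

*Both actions terminal.* Here $U_2(\cdot,y)\le0=U_2(x_*,y)$, and likewise with $x$ in place of $y$. So neither player loses.

*Both actions forward.* No refutation term appears. Indeed, the only objections in the image of $\phi$ are the $e_{s,\pi(s)}$, and a correct pass at $(s,j,a)$ has $j\ne\pi(s)$. Let $t_x$ and $h_x$ be the indicator vectors of the nodes $\mathrm{tl}(x)$ and $\mathrm{hd}(x)$, except that $h_x=0$ for a probe. Then

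$$\Gamma_\phi U_2(x,y)=\langle h_x-t_x,h_y+t_y\rangle+\langle h_y-t_y,h_x+t_x\rangle=2\langle h_x,h_y\rangle-2\langle t_x,t_y\rangle .$$

This is negative only if $x$ and $y$ are distinct actions at one node, or are the same probe. The honest actions at a question are its skip and its correct answer. So these two possibilities fall under (E1) and (E2).

*$x$ forward and $y$ terminal.* By definition,

$$\begin{aligned}\Gamma_\phi U_2(x,y)={}&\mathbf 1[x=z_o]+\mathbf 1[x\text{ refutes }y]+\mathbf 1[\mathrm{tl}(x)\in\Pi_y]-\mathbf 1[\mathrm{hd}(x)\in\Pi_y]\\&-\mathbf 1[\mathrm{tl}(y)=\mathrm{tl}(x)]-\mathbf 1[\mathrm{tl}(y)=\mathrm{hd}(x)\ne\mathcal R].\end{aligned}$$

The two terms involving $\Pi_y$ sum to $1$ if $x$ leaves $\Pi_y$, to $-1$ if $x$ enters it, and to $0$ otherwise. There are three possible negative contributions.

1. *$\mathrm{tl}(y)=\mathrm{tl}(x)$.* Then $x$ is the skip and $y$ is the correct answer of one question. This is (E1).

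2. *$\mathrm{tl}(y)=\mathrm{hd}(x)\ne\mathcal R$.* If $y$ is at $(s,j,a)$, then $x$ is the answer $a$ at $(s,j)$. Since $x$ is correct, $y$ is not void. So $y$ is a stop, and $x$ leaves $\Pi_y$. Otherwise $y=e_{s,j}$ and $x$ is a pass at some $(s,2k,a)$. Then $x$ leaves $\Pi_y$ if $j<2k$, and refutes $y$ if $j=2k$. In each case the negative term is cancelled.

3. *$x$ enters $\Pi_y$.* If $y=e_{s,j}$, then $x$ is a pass at some $(s,j,a)$. It refutes $y$, which cancels the negative term. If $y$ is a stop at $(s,j,a)$, then $x$ lies outside the scan of $s$, because forward actions increase the level. So $x$ is the skip of a question "who holds $s$?" Since $y$ is correct, it endorses the correct answer to that question. This is (E1).

Cases 2 and 3 cannot occur together, because $\mathrm{tl}(y)\notin\Pi_y$. Hence $\Gamma_\phi U_2(x,y)\ge\mathbf 1[x=z_o]$ for non-exceptional pairs. ∎

**Lemma 6.** Every honest pair other than $(x_*,x_*)$ satisfies $\Gamma_\phi U+5S\,\Gamma_\psi U\ge4$.

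*Proof.* The map $\psi$ moves only within questions, so $\Gamma_\psi U_1=\Gamma_\psi U_2=0$.

For $U_3$ we have $\Gamma_\phi U_3\ge-2$. Skips are never endorsed, so $\Gamma_\psi U_3\ge0$, and $\Gamma_\psi U_3\ge1$ in case (E1).

The term $\eta U_4$ contributes at least $-2\eta(1+5S)\ge-2$ in total.

The matrix $Z$ is antisymmetric, so $\Gamma_\phi Z(x,y)=Z(\phi(x),y)+Z(\phi(y),x)$. This is nonnegative because no action in the image of $\phi$ is marked, and it equals $2$ in case (E2). Also $\Gamma_\psi Z\ge0$, because the row of $Z$ at a skip is nonpositive and the row at a correct answer is zero.

Now add the bounds of Lemma 5. The total is at least $8-4$ for a non-exceptional pair. It is at least $8-5S+5S-4$ in case (E1), and at least $8-5S+2\Lambda-4$ in case (E2). ∎

### B.2 Wrong answers

**Lemma 7.** Let $x$ be a wrong answer with label $a$, and let $z$ be the skip at its node. Then every action $y$ satisfies

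$$[U(z,y)-U(x,y)]+\Lambda^{-1}[U(\rho(a),y)-U(x,y)]\ge\frac1{12S}.$$

*Proof.* We have $Z(x,y)=-\mathbf 1[y=\rho(a)]$. The skip $z$ is either unmarked or a probe with label $a$, so $Z(z,y)\ge Z(x,y)$. The rows of $U_1$ and $U_2$ at $x$ and $z$ agree. Thus the first bracket is at least $\eta-U_3(x,y)$.

If $y$ endorses $x$, then $y$ is a wrong answer with label $a$. Hence $Z(\rho(a),y)\ge U_3(x,y)$ for every $y$. Entries of $U-\Lambda Z$ differ by at most $4S$, so the second term is at least $U_3(x,y)-4S/\Lambda$. The sum is at least $\eta-4S/\Lambda=1/(12S)$. ∎

### B.3 The random map

Put $m=10^4S^4$ and define $P$ as follows.

- An honest $x$ moves to $\phi(x)$ with probability $1/m$, and to $\psi(x)$ with probability $5S/m$.
- A wrong answer $x$ moves to the skip at its node with probability $4/5$, and to $\rho(\ell(x))$ with probability $4/(5\Lambda)$.

With the remaining probability the action stays where it is. This map fixes $x_*$.

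By Lemma 6, the two expected gains in $U$ sum to at least $4/m$ on honest pairs other than $(x_*,x_*)$. By Lemma 7, a wrong answer gains at least $1/(15S)$ against any action. An honest action loses at most $(1+5S)\cdot100S^2/m\le3/(50S)$. So on a pair containing a wrong answer, the sum is at least $1/(150S)\ge4/m$.

Dividing by $100S^2$ gives the margin $4/(10^6S^6)=4\gamma$ for $\bar U$. ∎

## C Proof of Lemma 4

### C.1 One vertex of the tournament

The *fate* of the $j$th entrant at $v$ is $\pi_v^{-1}(j)$ if that entrant wins, and "eliminated" otherwise. We first show that reading fates adaptively finds winners at barely more than the average rate.

**Lemma 8.** Let $\pi_v$ be uniform. A randomized procedure reads the fates of distinct entrants one at a time. It stops after $\nu$ of them, having found $X$ winners. Then $\mathbb EX\le\frac12(1+1/D)\,\mathbb E\nu$.

*Proof.* Continue reading after the procedure stops, and let $X_t$ count the winners among the first $t$ entrants read. Given the past, the next entrant wins with probability $u_t=(k-X_t)/(2k-t)$. We have

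$$u_{t+1}-u_t=\frac{u_t-(X_{t+1}-X_t)}{2k-t-1},\qquad X_t-\frac t2=-(2k-t)\Big(u_t-\frac12\Big).$$

The first identity shows that $u_t$ is a martingale started at $1/2$.

Put $\lambda=2D$, so that $2k=\lambda^4$, and let $\nu'=\min\{\nu,2k-\lambda^3\}$. Before time $\nu'$, each increment has conditional variance at most $1/(4\lambda^6)$. Hence $\mathbb E(u_{\nu'}-\frac12)^2\le\mathbb E\nu'/(4\lambda^6)$. Optional stopping and Cauchy–Schwarz give

$$\mathbb E\Big[X_{\nu'}-\frac{\nu'}2\Big]=\mathbb E\Big[\nu'\Big(u_{\nu'}-\frac12\Big)\Big]\le\sqrt{2k\,\mathbb E\nu'}\cdot\frac{\sqrt{\mathbb E\nu'}}{2\lambda^3}\le\frac{\mathbb E\nu}{2\lambda}.$$

Between times $\nu'$ and $\nu$, the quantity $X_t-t/2$ grows by at most $(\nu-\nu')/2$. Since $\nu\le2k$, this is at most $\nu/(2\lambda)$. Therefore $\mathbb EX\le(\frac12+\frac1\lambda)\mathbb E\nu$. ∎

### C.2 Masked runs

For a contestant $a$ and a relay $r$, let $J(a,r)$ be the set of entries $(r,x)$ and $(x,r)$ with $\ell(x)=a$. These sets are pairwise disjoint. Write $Z=\sum_aZ_a$, where $Z_a$ is supported on $J(a,\rho(a))$. The matrix $Z_a$ is determined by $\rho(a)$ and the seats that $a$ holds, and $\|Z_a\|_F^2\le12Dk^2$.

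Say that $(a,r)$ is *hit* at the first time $t$ with

$$\beta^2\sum_{i\le t}\big\|Q_i|_{J(a,r)}\big\|_F^2\ge\kappa .$$

At time $T+1$, also declare all pairs $(a,r)$ hit for the contestant $a$ that the algorithm names. The total number of hit pairs is at most $\beta^2T/\kappa+R$. A contestant $a$ is *opened* when $(a,\rho(a))$ is hit. It suffices to bound the probability that the champion is opened.

Let $\mathcal B$ be a set of contestants. In the *$\mathcal B$-masked run*, the observation at time $t$ omits $Z_a$ for every $a\in\mathcal B$ that is still unopened after $Q_t$ has been chosen.

**Lemma 9.** Fix $(\pi,\rho)$ and a set $\mathcal B$ with $|\mathcal B|\le2k$. The transcripts of the real run and the $\mathcal B$-masked run are within total variation distance $\zeta$.

*Proof.* Let $\mathcal B_t$ be the set of contestants omitted at time $t$. By the chain rule and Cauchy–Schwarz, the KL divergence between the transcripts is

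$$\frac{\beta^2}2\,\mathbb E\sum_t\Big(\sum_{a\in\mathcal B_t}\langle Q_t,Z_a\rangle\Big)^2\le\frac{|\mathcal B|\cdot12Dk^2}2\sum_{a\in\mathcal B}\mathbb E\sum_{t:\,a\in\mathcal B_t}\beta^2\big\|Q_t|_{J(a,\rho(a))}\big\|_F^2 .$$

Each inner sum on the right is less than $\kappa$. So the divergence is at most $24Dk^4\kappa=2\zeta^2$, and Pinsker's inequality finishes the proof. ∎

Consequently, any $[0,1]$-valued function of $(\pi,\rho)$ and the transcript has expectations within $\zeta$ of each other in the two runs.

### C.3 Induction on the height

Let $\alpha_h$ be the expected fraction of seats at height $h$ whose holders are opened in the real run.

*Height zero.* Fix a contestant $a$. Condition on $\pi$, the other contestants' relays, the noise and the algorithm's randomness. Run the algorithm with $Z_a$ omitted throughout. List the relays $r$ for which $(a,r)$ is hit, in order of hitting time, breaking ties by index. This list and its length $n$ do not depend on $\rho(a)$.

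The $\{a\}$-masked run agrees with this run up to the moment $a$ is opened. So it opens $a$ exactly when $\rho(a)$ is on the list, which has probability $n/R$. It hits the $i$th listed pair whenever $\rho(a)$ is not among the first $i-1$ listed relays. The expected number of pairs $(a,r)$ that it hits is therefore at least

$$\sum_{i=1}^n\Big(1-\frac{i-1}R\Big)\ge\frac n2 .$$

Let $F_a$ be the fraction of the $R$ pairs $(a,r)$ that are hit. We have shown that $\mathbb P(a\text{ opened})\le2\,\mathbb EF_a$ in the masked run. By Lemma 9, the real run satisfies $\mathbb P(a\text{ opened})\le2\,\mathbb EF_a+3\zeta$. Averaging over $a$ gives

$$\alpha_0\le\frac{2\beta^2T}{\kappa RL}+\frac2L+3\zeta .$$

*From height $h$ to height $h+1$.* Fix a vertex $v$ at height $h+1$. Condition on $\rho$ and on all injections except $\pi_v$. This determines the set $\mathcal B$ of the $2k$ entrants at $v$, and it determines $Z_a$ for every $a\notin\mathcal B$. For $a\in\mathcal B$, the matrix $Z_a$ is determined by the fate of $a$ at $v$.

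The $\mathcal B$-masked run can thus be simulated by a procedure that reads an entrant's fate exactly when that entrant is opened. Let $Y$ be the fraction of entrants that are opened, and $Y'$ the fraction of winners that are opened. Lemma 8 gives $\mathbb EY'\le(1+1/D)\,\mathbb EY$ in the masked run. By Lemma 9, the same holds in the real run with additive error $3\zeta$. Averaging over $v$ gives

$$\alpha_{h+1}\le(1+1/D)\,\alpha_h+3\zeta .$$

*The root.* Iterating gives $\alpha_D\le e(\alpha_0+3D\zeta)$. The champion holds one of the $k$ root seats, so it is opened with probability at most

$$k\alpha_D\le e\Big(\frac{2\beta^2T}{\kappa R2^D}+\frac2{2^D}+6kD\zeta\Big)\le e\Big(\frac2{100}+\frac2{256}+\frac3{100}\Big)<\frac16 .\qquad∎$$

## D Proofs of the Lower Bounds

Note that $\gamma=\Theta(D^{-60})$ and $\kappa=\Theta(D^{-27})$. Throughout, $(\pi,\rho)$ is drawn as in Lemma 4.

### D.1 Proof of Theorem 1

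Let $D$ be the largest integer with $14Dk^32^D\le N$ and $\gamma\ge2\varepsilon$. For large $N$ and small $\varepsilon$, we have $8\le D\le\log_2N$. By maximality,

$$2^D=\Omega\big(N/(\log N)^{13}\big)\qquad\text{or}\qquad D\ge\varepsilon^{-1/61}.\tag{1}$$

Let $G$ be an $N\times N$ matrix of independent $\mathcal N(0,1)$ entries. Consider the symmetric game

$$A=\bar U+\sigma G,\qquad\sigma=\frac{\gamma}{8\sqrt{\log N}} .$$

With probability at least $1-2N^{-6}$, every entry of $\sigma G$ has absolute value at most $\gamma/2$. On this event $A\in[-1,1]^{N\times N}$. By Lemma 3, $A$ is then $2\gamma$-pinned at $x_*$, and hence $4\varepsilon$-pinned. By Lemma 2, every $\varepsilon$-CE puts mass at least $1/2$ on $(x_*,x_*)$.

Put $T_0=\sigma^2\kappa R2^D/100$. Suppose the algorithm makes at most $T_0/10$ expected queries on every $4\varepsilon$-pinned game. Run it on $A$, and halt it if it attempts more than $T_0$ queries. By Markov's inequality, it returns an $\varepsilon$-CE on the above event with overall probability at least

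$$(1-2N^{-6})\Big(\frac23-\frac1{10}\Big)\ge\frac12 .$$

Draw $(x,y)$ from the output and name $\ell(x)$, or an arbitrary contestant if this is undefined. We name the champion with probability at least $1/4$.

Next we express this procedure in the model of Lemma 4. Since $B=A^\top$, each query has the form $\langle Q,A\rangle$. We may replace $Q$ by its normalized component orthogonal to the earlier queries, or by zero if that component vanishes. The original answer can be recovered from the new answer and the earlier ones.

Condition on $(\pi,\rho)$, the algorithm's randomness and the earlier answers. The component of $G$ orthogonal to the earlier queries is still standard Gaussian. So each nonzero query returns $\langle Q_t,\bar U\rangle+\sigma g_t$, with $g_t$ a fresh $\mathcal N(0,1)$ variable. Subtracting the known part of $\bar U$ and dividing by $\sigma$ leaves

$$\beta\langle Q_t,Z\rangle+g_t,\qquad\beta=\frac{\Lambda}{100S^2\sigma}\le\frac1\sigma .$$

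Since $\beta^2T_0\le\kappa R2^D/100$, Lemma 4 bounds the probability of naming the champion by $1/6$. This is a contradiction.

Hence on some $4\varepsilon$-pinned game the expected number of queries exceeds

$$\frac{T_0}{10}=\Omega\Big(\frac{N\,2^D}{D^{147}\log N}\Big).$$

Together with (1), this gives the stated bound for small enough $c$ and large enough $C$. Enlarging $C$ so that $\varepsilon\le(\log N)^{-C}$ implies $2^{\varepsilon^{-c}}\ge N$ gives the last claim. ∎

### D.2 Proof of Corollary 1

A full-information round consists of $2N$ linear queries, which gives the first claim.

For the second, take $\varepsilon=(\log N)^{-C}$ and $T=\lfloor N/(3(\log N)^C)\rfloor$. The distribution $\frac1T\sum_{t\le T}p_t\otimes q_t$ is an $\varepsilon$-CE exactly when both swap regrets are at most $\varepsilon T$. By the first claim, on some game this fails with probability more than $1/3$. On that game the larger swap regret has expectation at least $\varepsilon T/3\ge N/(10(\log N)^{2C})$. ∎

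### D.3 Proof of Theorem 2

Let $D$ be the largest integer with $14Dk^32^D\le N$, and put $\theta=\Delta/(4\gamma)$. For large $C$ we have $\theta\le1$. By Lemma 3, the game $\theta\bar U$ is $\Delta$-pinned at $x_*$. By Lemma 2, each of its $\Delta/4$-CE puts mass at least $1/2$ on $(x_*,x_*)$.

After the known part of the payoffs is subtracted, a noisy round is two observations of the form in Lemma 4, with $\beta\le\theta$. Put $T_0=\kappa R2^D/(100\theta^2)$. Suppose the algorithm used at most $T_0/20$ expected rounds on each of these games. Halting it after $T_0/2$ rounds and sampling from its output would name the champion with probability at least $\frac12(\frac23-\frac1{10})>\frac16$. This contradicts Lemma 4.

So on some game it uses more than

$$\frac{T_0}{20}=\Omega\Big(\frac{N\,2^D}{\Delta^2D^{147}}\Big)=\Omega\Big(\frac{N^2}{\Delta^2(\log N)^{160}}\Big)$$

rounds in expectation. ∎
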